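\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\Exp}{\mathbb E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Sym}{Sym}
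\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[Affine actions of topological full groups]{Affine actions of topological full groups on superreflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topological full group of the two-sided full shift has no proper uniformly Lipschitz affine action on any superreflexive Banach space.
In particular it lacks the Haagerup property, unlike its one-sided counterpart, Thompson's group $V$.
The full group of a sofic shift has such an action exactly when the entropy is zero, and it is then amenable.
We also construct a free minimal $\Z^2$-subshift whose full group has no such action.
This yields a finitely generated simple group that acts properly on no superreflexive space, although each of its infinite subsets is unbounded for some isometric action on a Hilbert space.
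\end{abstract}

\maketitle

\section*{Introduction}

The topological full group $[[X]]$ of a Cantor dynamical system $X$ consists of the homeomorphisms that locally agree with the dynamics.
These groups have supplied many examples in analytic group theory.
They are amenable for minimal $\Z$-actions \cite{JM13}, while for minimal $\Z^2$-actions they may contain free groups \cite{EM13}.
For a one-sided irreducible shift of finite type they are non-amenable but have the Haagerup property, that is, they act properly by isometries on a Hilbert space \cite{Hughes09,Matui15}.
The basic case is the one-sided full shift on two letters, whose full group is Thompson's group $V$ \cite{Farley03}.

It is natural to ask whether the Haagerup property survives for \emph{two-sided} shifts.
The first obstruction that comes to mind is absent: the full group of a $\Z^d$-subshift has no infinite Kazhdan subgroup \cite{JdlS15}.
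One may also ask for less and replace the Hilbert space by a superreflexive space.
This is a real weakening, since every hyperbolic group acts properly on some $\ell^p$ \cite{Yu05}.
Reflexivity alone would be no condition at all, as every countable group acts properly on a reflexive space \cite{BG05}.

{\bf \underline{Short outline.}}
We answer both questions in the negative.
We attach a finitely generated group to a simple combinatorial datum that we call a \emph{horseshoe}.
This group contains many commuting groups of the same kind, and large families of their generators can be applied simultaneously by short words.
We show that this is incompatible with a proper action on a superreflexive space.
We then locate horseshoes in topological full groups.

{\bf \underline{Detailed content and main results.}}
\begin{center}{\bf In the rest of the introduction, an action on a Banach space is affine and has uniformly bounded linear parts.}\end{center}

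\textbf{Horseshoes.}
A \emph{horseshoe} on a set $Y$ is a pair $\bu=(u_0,u_1)$ of partial bijections of $Y$, with disjoint domains and disjoint ranges, such that no finite composition of $u_0$'s and $u_1$'s is empty.
The model is the two-sided shift cut in two according to the letter at the origin.
Given distinct $a,b,c\in\{1,\dots,5\}$ and $\beta\in\{0,1\}$, consider the permutation of $Y\times\{1,\dots,5\}$ whose non-trivial cycles are
\[(y,a)\mapsto(y,b)\mapsto(u_\beta y,c)\mapsto (y,a),\qquad y\in\dom u_\beta.\]
These permutations form a finite set $S(\bu)$, and generate a group $G(\bu)$.

\begin{letterthm}\label{thm:A}
Let $\bu$ be a horseshoe and let $G(\bu)$ act on a superreflexive Banach space $E$.
There is a constant $K$ such that, for every $\xi\in E$, infinitely many $g\in G(\bu)$ satisfy
\[\|g\xi-\xi\|\le K\max_{s\in S(\bu)}\|s\xi-\xi\|.\]
In particular, the action is not proper.
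\end{letterthm}

The combinatorial half of the proof is Proposition \ref{prop:boxes}.
The geometric half consists of Propositions \ref{prop:rank-one} and \ref{prop:selection}, which hold for any group.

\textbf{Sofic shifts.}
For sofic shifts, and thus for shifts of finite type, we obtain a complete answer.

\begin{letterthm}\label{thm:B}
For a two-sided sofic shift $X$ the following are equivalent:
\begin{enumerate}[i]
\item $X$ has zero entropy;
\item $[[X]]$ is amenable;
\item $[[X]]$ has the Haagerup property;
\item $[[X]]$ acts properly on a superreflexive Banach space.
\end{enumerate}
In particular, all four fail for the full shift on at least two letters.
\end{letterthm}

This is proven in Section \ref{sec:sofic}.

\textbf{Relative property (T).}
A subset $\Omega$ of a countable group $G$ has \emph{relative property (T)} when $\Omega\xi$ is bounded for every isometric action of $G$ on a Hilbert space and every point $\xi$, see \cite[Theorem 1.1]{Cornulier06}.
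An infinite subset of this kind is the usual reason for the Haagerup property to fail.
The next result, proven in Section \ref{sec:relT}, shows that it is not the reason here.

\begin{letterthm}\label{thm:C}
Let $d\le 2$ and let $X$ be a topologically free $\Z^d$-subshift.
Every infinite subset of $[[X]]$ is unbounded for some isometric action of $[[X]]$ on a Hilbert space.
\end{letterthm}

Horseshoes fit in the rows of a minimal $\Z^2$-subshift.
Combining Theorems \ref{thm:A} and \ref{thm:C} we deduce the following in Section \ref{sec:simple}.

\begin{lettercor}\label{cor:D}
The following assertions hold.
\begin{enumerate}[i]
\item There is a free minimal $\Z^2$-subshift whose topological full group acts properly on no superreflexive Banach space.
\item There is a finitely generated group that acts properly on no superreflexive Banach space and has no infinite subset with relative property (T). It may be chosen simple, or residually finite.
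\end{enumerate}
\end{lettercor}

By \cite{JM13} one cannot replace $\Z^2$ by $\Z$ in item i.

\underline{\textbf{The question of Akemann and Walter, and other earlier work.}}
Akemann and Walter asked, in an equivalent form, whether a group without the Haagerup property must have an unbounded subset with relative property (T), see \cite{AW81} and \cite[Question 2.1.5]{Cornulier06}.
Cornulier showed that subgroups are not enough \cite{Cornulier06}, and further examples are due to Chifan and Ioana \cite{CI11}.
Tessera showed that the answer becomes positive if subsets are replaced by sequences of probability measures escaping to infinity \cite{Tessera09}.
Item ii gives a negative answer for subsets, even when properness fails on all superreflexive spaces at once.
In this respect our groups are very different from higher rank lattices, where proper actions on superreflexive spaces are excluded by fixed point theorems \cite{Lafforgue08,Oppenheim23,dLdlS23}.
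They differ in the same way from the Brin--Thompson groups $nV$, which are topological full groups with property (T) when $n$ is large \cite{SS26}.

The only substantial result quoted in the proof of Theorem \ref{thm:A} is Pisier's renorming theorem \cite{Pisier75}, but we borrow several ideas.
Commutators of $3$-cycles are the standard way to generate full groups \cite{Matui06,Nekrashevych19}, and balancing commutators to get short words goes back to Barrington \cite{Barrington89}.
In Lemma \ref{lem:rank-one} one random choice is reused in many coordinates, as in Nisan's pseudorandom generator \cite{Nisan92}.
The telescoping sum in Proposition \ref{prop:selection} adapts the martingale inequality of \cite{Pisier75}, and the repeated halving of a displacement is modelled on an argument of Shalom \cite{Shalom00}.
Recurrence of $\Z$ and $\Z^2$ is exploited for full groups in \cite{JNS16,JdlS15}.

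\section{Preliminaries}

This section sets up the notation and collects the facts used later.

{\bf Convention.}
Groups are discrete and Banach spaces are real.
Maps compose from right to left and $[g,h]=ghg^{-1}h^{-1}$.
The field with three elements is $\F_3$.

\subsection{Affine actions on superreflexive spaces}

We write $\bar f$ for the linear part of an affine map $f$.
An affine action of a group $G$ on a Banach space $E$ is \emph{uniformly Lipschitz} if $\sup_g\|\bar g\|<\infty$.
It is \emph{proper} if $\{g\in G:\|g\xi-\xi\|\le R\}$ is finite for all $\xi\in E$ and $R>0$.
Properness passes to subgroups and is unaffected by an equivalent renorming.

A Banach space is \emph{superreflexive} if it has an equivalent uniformly convex norm.
The dual of a superreflexive space is superreflexive.
We use the following theorem of Pisier \cite{Pisier75}.

\begin{theorem}\label{thm:Pisier}
If $E$ is superreflexive, then there are an equivalent norm $\|\cdot\|_0$ and constants $2\le p<\infty$, $c_0>0$ such that
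\[\Big\|\frac{x+y}2\Big\|_0^p+c_0\Big\|\frac{x-y}2\Big\|_0^p\le\frac{\|x\|_0^p+\|y\|_0^p}2\quad\text{for all }x,y\in E.\]
\end{theorem}

We renorm equivariantly, as in \cite{BFGM07}, to obtain a substitute for Pythagoras' theorem.

\begin{lemma}\label{lem:renorm}
Let $\Gamma$ be a bounded group of linear operators on a superreflexive space $E$.
There are an equivalent $\Gamma$-invariant norm and constants $2\le p<\infty$, $0<c\le1$ such that
\begin{equation}\label{eq:PI}\tag{PI}
\|Qx\|^p+c\|x-Qx\|^p\le\|x\|^p
\end{equation}
for every $x\in E$ and every linear projection $Q$ of norm at most one.
\end{lemma}

\begin{proof}
Take $\|\cdot\|_0,p,c_0$ from Theorem \ref{thm:Pisier} and let $B$ bound the corresponding operator norms on $\Gamma$.
The norm $\|x\|:=\sup_{g\in\Gamma}\|gx\|_0$ is invariant, and $B^{-1}\|x\|\le\|gx\|_0\le\|x\|$ for all $g\in\Gamma$.
Apply Theorem \ref{thm:Pisier} to $gx,gy$ and take a supremum over $g$.
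We find that $\|\cdot\|$ satisfies the same inequality with the constant $c_1:=c_0B^{-p}$.
Now take $y=Qx$.
Since $Q$ maps $(x+Qx)/2$ to $Qx$, we obtain
\[\|Qx\|^p+c_12^{-p}\|x-Qx\|^p\le\frac{\|x\|^p+\|Qx\|^p}2.\]
This gives \eqref{eq:PI} with $c=\min(1,2^{1-p}c_1)$.
\end{proof}

{\bf Displacement and averages.}
Suppose that $G$ acts by affine isometries on $E$.
For a finite subset $S\subset G$, a finite subgroup $A\subset G$ and $\xi\in E$, put
\[\disp(S,\xi):=\max_{s\in S}\|s\xi-\xi\|,\qquad P_A\xi:=\frac1{|A|}\sum_{a\in A}a\xi.\]
The map $P_A$ is affine, idempotent and $1$-Lipschitz. Its linear part $\bar P_A$ is a projection of norm at most one.
We will use the following facts freely.

\begin{observation}\label{obs:basic}
\begin{enumerate}[i]
\item We have $\|P_A\xi-\xi\|\le\disp(A,\xi)\le2\|P_A\xi-\xi\|$.
\item If $f_1,\dots,f_n\colon E\to E$ are $1$-Lipschitz, then $\|f_1\cdots f_n\xi-\xi\|\le\sum_j\|f_j\xi-\xi\|$.
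\item If two subgroups commute, then convex combinations of elements of the first commute with convex combinations of elements of the second. If $A,A'$ are commuting finite subgroups, then $P_AP_{A'}=P_{AA'}$.
\end{enumerate}
\end{observation}

\subsection{Topological full groups}

A \emph{$\Z^d$-subshift} is a non-empty closed subset $X\subset \mathcal A^{\Z^d}$, with $\mathcal A$ finite, that is invariant under the shift action $(j,x)\mapsto j\cdot x$.
For $d=1$ we write $\sigma$ for the left shift.
A \emph{sofic shift} is the $\Z$-subshift of labels of bi-infinite paths in a finite directed graph with labelled edges.
The graph can be chosen \emph{right-resolving}, meaning that distinct edges with the same source have distinct labels \cite[Section 3.3]{LM95}.

The \emph{topological full group} $[[X]]$ is the group of homeomorphisms $g$ of $X$ for which there is a continuous map $c_g\colon X\to\Z^d$ with $g(x)=c_g(x)\cdot x$.
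It is countable.
We say that $X$ is \emph{topologically free} if the points with trivial stabiliser are dense.
In that case $c_g$ is unique and $c_{gh}=c_g\circ h+c_h$.

The \emph{alternating full group} $\mathsf A(X)$ is generated by the elements of order three of $[[X]]$ that cyclically permute three disjoint clopen sets and fix all other points.
The following is a special case of results of Nekrashevych \cite{Nekrashevych19}.

\begin{theorem}\label{thm:Nek}
If $X$ is a free minimal $\Z^d$-subshift, then $\mathsf A(X)$ is simple and finitely generated.
\end{theorem}

\subsection{Partial bijections and $3$-cycles}

A \emph{partial bijection} of a set $Y$ is a bijection $v\colon\dom v\to\ran v$ between subsets of $Y$.
A composition $wv$ is taken on the largest set where it makes sense.
If $v,w$ have disjoint domains and disjoint ranges, we call them \emph{orthogonal} and write $v\sqcup w$ for their union.

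The five copies of $Y$ in $Y\times\{1,\dots,5\}$ are called \emph{tracks}.
For distinct $a,b,c\in\{1,\dots,5\}$ let $x_{abc}(v)$ be the product of the $3$-cycles
\[\big((y,a)\ \ (y,b)\ \ (vy,c)\big),\qquad y\in\dom v.\]
These cycles are disjoint since $v$ is injective. Hence $x_{abc}(v)^3=1$.

\begin{lemma}\label{lem:relations}
Let $\{a,b,c,d,e\}=\{1,\dots,5\}$ and let $v,w$ be partial bijections of $Y$. We have:
\begin{enumerate}[i]
\item $x_{abc}(v\sqcup w)=x_{abc}(v)\,x_{abc}(w)$ when $v,w$ are orthogonal;
\item $x_{abc}(v^{-1})=x_{edb}(v)\,x_{dca}(v)\,x_{edb}(v)^{-1}$;
\item $x_{abc}(wv)=x_{aed}(v)\,[x_{bed}(v),x_{adc}(w)]\,x_{aed}(v)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item i is clear.

\textit{Proof of ii.}
The cycles of $x_{dca}(v)$ are $\big((vy,a)\ (y,d)\ (y,c)\big)$ for $y\in\dom v$.
The permutation $x_{edb}(v)$ fixes the tracks $a,c$ pointwise and sends $(y,d)$ to $(vy,b)$.
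The conjugate thus has the cycles $\big((vy,a)\ (vy,b)\ (y,c)\big)$, as required.

\textit{Proof of iii.}
Put $g=x_{bed}(v)$ and $h=x_{adc}(w)$.
Their supports can only meet in the track $d$, and each of their $3$-cycles has exactly one point there.
Hence a non-trivial orbit of $\langle g,h\rangle$ is either a single cycle, on which $[g,h]$ is trivial, or the union of two cycles meeting in one point $o=(vy,d)$ with $y\in\dom(wv)$.
On an orbit of the second kind $[g,h]$ is the $3$-cycle
\[(o\ \ go\ \ ho)=\big((vy,d)\ \ (y,b)\ \ (wvy,c)\big).\]
Finally, $x_{aed}(v)$ fixes the tracks $b,c$ pointwise and sends $(vy,d)$ to $(y,a)$.
\end{proof}

\section{Horseshoes and their groups}

In this section we show that the group of a horseshoe contains many commuting horseshoe groups, and we bound the length of certain products of their generators.

\subsection{Horseshoes}

\begin{definition}
A \emph{horseshoe} on $Y$ is a pair $\bu=(u_0,u_1)$ of orthogonal partial bijections of $Y$ such that
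\[Y[\alpha]:=\dom(u_{\alpha_{n-1}}\cdots u_{\alpha_0})\]
is non-empty for every binary word $\alpha=\alpha_0\cdots\alpha_{n-1}$ with $n\ge1$.
Its \emph{shift} is $t:=u_0\sqcup u_1$.
We list the $120$ elements $x_{abc}(u_\beta)$ as $s_1(\bu),\dots,s_{120}(\bu)$, using one fixed ordering of the indices $(a,b,c,\beta)$.
They form the set $S(\bu)$ and generate the group $G(\bu)$.
\end{definition}

A point $y$ lies in $Y[\alpha]$ exactly when $t^jy$ is defined and belongs to $\dom u_{\alpha_j}$ for all $0\le j<n$.
Thus distinct words of equal length give disjoint sets $Y[\alpha]$.

\begin{example}
On $Y=\{0,1\}^\Z$ the restrictions $u_\beta$ of $\sigma$ to $\{y:y_0=\beta\}$ form a horseshoe.
On one-sided sequences the same formula does not, because $u_0$ and $u_1$ are then both onto.
This is why our argument does not apply to Thompson's group $V$.
\end{example}

\subsection{Children of a horseshoe}\label{sec:children}

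Fix integers $\ell,r\ge1$ and put
\[\Sigma:=\{0,1\}^r,\qquad I:=\Sigma^\ell,\qquad n:=\ell r+1.\]
We regard the elements of $I$ as binary words of length $\ell r$.

\begin{definition}
For $i\in I$ and $\beta\in\{0,1\}$ let $u^i_\beta$ be the restriction of $t^n$ to $Y[i\beta i]$.
The pairs $\bu^i:=(u^i_0,u^i_1)$ are the \emph{children} of $\bu$.
\end{definition}

Informally, $\bu^i$ moves along stretches of the form $i\beta_1i\beta_2i\cdots$ and only reads the letters $\beta_j$.

\begin{lemma}\label{lem:children}
Each child $\bu^i$ is a horseshoe on $Y$, and the domain of its shift is strictly contained in $\dom t$.
The groups $G(\bu^i)$, $i\in I$, pairwise commute.
\end{lemma}

\begin{proof}
The maps $u^i_\beta$ are restrictions of the injective map $t^n$ to disjoint sets, so they are pairwise orthogonal.
The domain of $u^i_{\beta_q}\cdots u^i_{\beta_1}$ is $Y[i\beta_1i\cdots\beta_qi]$, which is non-empty.
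Hence $\bu^i$ is a horseshoe.
Both the domain and the range of $u^i_\beta$ lie in $Y[i]$.
This set is contained in one of the two non-empty sets $\dom u_0,\dom u_1$, which gives the strict inclusion.
Moreover, $G(\bu^i)$ is supported in $Y[i]\times\{1,\dots,5\}$, and these sets are pairwise disjoint.
\end{proof}

\subsection{Short words for boxes}

A \emph{box} is a subset of $I$ of the form $J=J_1\times\dots\times J_\ell$ with $J_q\subset\Sigma$.
A box may have $2^{\ell r}$ elements. The point of the next proposition is that the exponent in the bound does not involve $\ell$.

\begin{proposition}\label{prop:boxes}
There is a constant $C_\ell$, depending only on $\ell$, such that for every $r\geq1$, every horseshoe $\bu$, every box $J$ and every $1\le\kappa\le120$, the element $\prod_{i\in J}s_\kappa(\bu^i)$ is a product of at most $C_\ell\,2^rr^6$ elements of $S(\bu)$ and their inverses.
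In particular, $G(\bu^i)\subset G(\bu)$ for all $i\in I$.
\end{proposition}

\begin{proof}
For a partial bijection $v$, let $\cost(v)\in[0,\infty]$ be the maximum over $(a,b,c)$ of the word length of $x_{abc}(v)$ with respect to $S(\bu)$.
Lemma \ref{lem:relations} gives
\begin{gather*}
\cost(v\sqcup w)\le\cost(v)+\cost(w),\qquad\cost(v^{-1})\le3\cost(v),\\
\cost(wv)\le6\max(\cost(v),\cost(w)).
\end{gather*}
By repeatedly cutting a product in halves we deduce
\begin{equation}\label{eq:balanced}
\cost(v_1\cdots v_q)\le6^{\lceil\log_2q\rceil}\max_j\cost(v_j)\le6q^3\max_j\cost(v_j).
\end{equation}
In the rest of the proof the implied constants depend only on $\ell$.

The maps $u_\beta^{\pm1}$ and $t^{\pm1}$ have cost at most $6$.
For $0\le j\le2\ell r$ put
\[\tau_{j,\beta}:=t^{-j}u_\beta^{-1}u_\beta t^j.\]
This is the identity map of $\{y:t^jy\in\dom u_\beta\}$.
By \eqref{eq:balanced}, both $\tau_{j,\beta}$ and $t^n$ have cost $O(r^3)$.
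For $1\le q\le\ell$ define
\[f_q:=\bigsqcup_{\gamma\in J_q}\ \prod_{j=0}^{r-1}\tau_{(q-1)r+j,\gamma_j}\,\tau_{n+(q-1)r+j,\gamma_j}.\]
This is the identity map of the set of points that read one and the same word of $J_q$ from position $(q-1)r$ and from position $n+(q-1)r$.
The union has at most $2^r$ terms, which are pairwise orthogonal and have cost $O(r^6)$ by \eqref{eq:balanced}.
Hence $\cost(f_q)=O(2^rr^6)$.

The product $\tau_{\ell r,\beta}f_1\cdots f_\ell$ is the identity map of $\bigsqcup_{i\in J}Y[i\beta i]$. Therefore
\[\bigsqcup_{i\in J}u^i_\beta=t^n\,\tau_{\ell r,\beta}\,f_1\cdots f_\ell,\]
and this map has cost $O(2^rr^6)$ by \eqref{eq:balanced}.
We conclude using item i of Lemma \ref{lem:relations}.
The last assertion follows since singletons are boxes.
\end{proof}

\section{Affine actions of horseshoe groups}

We first prove two general estimates and then combine them with Proposition \ref{prop:boxes}.

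\begin{center}{\bf Until the proof of Theorem \ref{thm:A}, we fix a group $G$ acting by affine isometries on a superreflexive space $E$ whose norm satisfies \eqref{eq:PI} with constants $p$ and $c$.}\end{center}

\subsection{From boxes to all functions}

When a finite $\F_3$-vector space is given with a homomorphism to $G$, we let it act on $E$ through that homomorphism.

\begin{lemma}\label{lem:rank-one}
There is a constant $C$, depending only on $p$ and $c$, with the following property.
Let $m\ge2$ and let $U,W$ be finite $\F_3$-vector spaces with $\dim W\le m$.
For every homomorphism $U\ot W\to G$ and every $\xi\in E$ we have
\[\disp(U\ot W,\xi)\le C\log(m)\,\max_{a\in U}\disp(a\ot W,\xi).\]
\end{lemma}

\begin{proof}
Put $\theta:=(1-c(2/3)^p)^{1/p}\in(0,1)$ and let $N$ be the least integer with $4m\theta^N\le1$.
Let $a_1,\dots,a_N$ be independent uniform random elements of $U$, and let $U'$ be their span.

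\textbf{Claim.} For every linear isometric action of $U$ on $E$ and every $x\in E$ we have $\Exp\|P_{U'}x-P_Ux\|\le2\theta^N\|x\|$.

Let $y\in E$ satisfy $P_Uy=0$ and let $a\in U$ be uniform.
The vector $P_{\langle a\rangle}y$ is the mean of the images of $y$ under $0$, $a$ and $2a$.
Since $a$ and $2a$ are both uniform, its expectation is $y/3$.
Jensen's inequality gives $\Exp\|y-P_{\langle a\rangle}y\|^p\ge(2/3)^p\|y\|^p$.
By \eqref{eq:PI} we get $\Exp\|P_{\langle a\rangle}y\|^p\le\theta^p\|y\|^p$, and so $\Exp\|P_{\langle a\rangle}y\|\le\theta\|y\|$.
The vector $P_{\langle a\rangle}y$ is again in the kernel of $P_U$, and $P_{U'}=P_{\langle a_N\rangle}\cdots P_{\langle a_1\rangle}$.
By independence, $\Exp\|P_{U'}y\|\le\theta^N\|y\|$.
Taking $y=x-P_Ux$ proves the claim.

Move the origin of $E$ to the point $P_{U\ot W}\xi$.
Then $U\ot W$ acts linearly and $P_{U\ot W}\xi=0$.
Let $w_1,\dots,w_q$ be a basis of $W$, and put $P_j:=P_{U\ot w_j}$ and $P'_j:=P_{U'\ot w_j}$. We have
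\[P_{U'\ot W}\xi=P'_q\cdots P'_1\xi-P_q\cdots P_1\xi=\sum_{j=1}^qP'_q\cdots P'_{j+1}(P'_j-P_j)P_{j-1}\cdots P_1\xi.\]
The vectors $P_{j-1}\cdots P_1\xi$ are not random and have norm at most $\|\xi\|$.
Applying the claim to each of them gives
\[\Exp\|P_{U'\ot W}\xi\|\le2m\theta^N\|\xi\|\le\|\xi\|/2.\]
Fix $a_1,\dots,a_N$ for which $\|P_{U'\ot W}\xi\|\le\|\xi\|/2$.
Since $U'\ot W=\sum_ja_j\ot W$, we obtain
\[\disp(U\ot W,\xi)\le2\|\xi\|\le4\|\xi-P_{U'\ot W}\xi\|\le4\sum_{j=1}^N\disp(a_j\ot W,\xi).\]
This proves the lemma, as $N/\log m$ is bounded in terms of $\theta$.
\end{proof}

We keep the notation $I=\Sigma^\ell$ of Section \ref{sec:children}, and write $1_J\in\F_3^I$ for the indicator function of a subset $J\subset I$.

\begin{proposition}\label{prop:rank-one}
For every homomorphism $\F_3^I\to G$ and every $\xi\in E$ we have
\[\disp(\F_3^I,\xi)\le2^\ell\,(C\log|I|)^{\ell-1}\max_{J\text{ box}}\|1_J\xi-\xi\|.\]
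\end{proposition}

\begin{proof}
Write $\F_3^I=U^{\ot\ell}$ with $U=\F_3^\Sigma$.
Apply Lemma \ref{lem:rank-one} with $m=|I|$ to $U\ot U^{\ot(\ell-1)}$, then to the subgroups $a_1\ot U\ot U^{\ot(\ell-2)}$, and so on.
After $\ell-1$ steps, $\disp(\F_3^I,\xi)$ is bounded by $(C\log|I|)^{\ell-1}$ times the largest displacement of $\xi$ under a tensor $a_1\ot\dots\ot a_\ell$.
Each $a_q$ is a difference of two indicator functions.
Such a tensor is therefore a signed sum of $2^\ell$ indicator functions of boxes.
\end{proof}

\subsection{Choosing one of many commuting subgroups}

We need an approximate averaging operator over the group generated by several finite subgroups, with a bound on its length.

\begin{lemma}\label{lem:absorb}
For all $k\ge1$ and $\varepsilon>0$ there is $N\ge1$, depending only on $k,\varepsilon$ and the action, with the following property.
Given finite subgroups $A_1,\dots,A_k\subset G$, put
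\[R:=P_{A_1}\cdots P_{A_k},\qquad Z:=\frac1N\sum_{j=0}^{N-1}R^j.\]
Then $\|\bar Z(1-\bar P_{A_\kappa})\|\le\varepsilon$ for all $1\le\kappa\le k$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:renorm} to the group of adjoints $\bar g^*$, $g\in G$.
We get an equivalent invariant norm $|\cdot|$ on $E^*$ satisfying \eqref{eq:PI} with some constants $p',c'$.
The projections $Q_\kappa:=\bar P_{A_\kappa}^*$ are contractive for $|\cdot|$, and $\bar R^*=Q_k\cdots Q_1$.
For $y\in E^*$ put $y_0:=y$ and $y_\kappa:=Q_\kappa y_{\kappa-1}$.
Summing \eqref{eq:PI} gives
\[c'\sum_{\kappa=1}^k|y_{\kappa-1}-y_\kappa|^{p'}\le|y|^{p'}-|\bar R^*y|^{p'}.\]
Since $(1-Q_\kappa)y=(1-Q_\kappa)(y-y_\kappa)$, we deduce that
\[|(1-Q_\kappa)y|^{p'}\le\frac{(2k)^{p'}}{c'}\big(|y|^{p'}-|\bar R^*y|^{p'}\big).\]
Apply this to $(\bar R^*)^jy$ and average over $0\le j<N$.
The right-hand side telescopes, and convexity yields
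\[|(1-Q_\kappa)\bar Z^*y|\le2k\,(c'N)^{-1/p'}|y|.\]
The operator $(1-Q_\kappa)\bar Z^*$ is the adjoint of $\bar Z(1-\bar P_{A_\kappa})$.
As $|\cdot|$ is equivalent to the dual norm and does not depend on the subgroups, any large $N$ works.
\end{proof}

\begin{proposition}\label{prop:selection}
For all $m,k\ge1$ there is a constant $M$, depending only on $m,k$ and the action, with the following property.
Let $A_{i,\kappa}\subset G$, for $1\le i\le m$ and $1\le\kappa\le k$, be finite subgroups such that $A_{i,\kappa}$ commutes with $A_{i',\kappa'}$ whenever $i\ne i'$.
Suppose that $\xi\in E$ and $\delta\geq0$ satisfy
\[\disp(A_{1,\kappa}\cdots A_{m,\kappa},\xi)\le\delta\quad\text{for all }\kappa.\]
Then there are an index $i$ and a point $\eta\in E$ such that $\|\eta-\xi\|\le M\delta$ and
\[\disp(A_{i,\kappa},\eta)\le2\Big(\frac{2k}{cm}\Big)^{1/p}\delta\quad\text{for all }\kappa.\]
\end{proposition}

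\begin{proof}
Put $\varepsilon:=1/(mp)$ and take $N$ from Lemma \ref{lem:absorb}.
Let $Z_i$ be the affine map that this lemma attaches to $A_{i,1},\dots,A_{i,k}$, and write $P_{i,\kappa}$ for $P_{A_{i,\kappa}}$.
These maps are $1$-Lipschitz, and those with different indices $i$ commute.
Define
\[\eta_0:=\xi,\qquad\eta_i:=Z_i\eta_{i-1}.\]
Each $P_{i,\kappa}$ moves $\xi$ by at most $\delta$, so each $Z_i$ moves $\xi$ by at most $Nk\delta$.
Hence $\|\eta_i-\xi\|\le M\delta$ for all $i$, with $M:=mNk$.

Fix $\kappa$ for the moment.
Write $P_i:=P_{i,\kappa}$ and $P_{>i}:=P_{i+1}\cdots P_m$, where $P_{>m}$ is the identity.
Consider the vectors
\[x_i:=\eta_i-P_{>i}\eta_i\quad(0\le i\le m),\qquad y_i:=\eta_{i-1}-P_{>i}\eta_{i-1}\quad(1\le i\le m).\]
Since $P_{>i}$ commutes with $Z_1,\dots,Z_i$, we have
\[x_i=\bar Z_iy_i,\qquad y_i=\bar Z_{i-1}\cdots\bar Z_1(\xi-P_{>i}\xi).\]
The map $P_{>i}$ is the average over a subgroup of $A_{1,\kappa}\cdots A_{m,\kappa}$.
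Thus all the $x_i$ and $y_i$ have norm at most $\delta$.

\textbf{Claim 1.} We have $c\,\|\eta_{i-1}-P_i\eta_{i-1}\|^p\le\|x_{i-1}\|^p-\|\bar P_iy_i\|^p$.

By definition $x_{i-1}=\eta_{i-1}-P_iP_{>i}\eta_{i-1}$.
As $P_i$ is idempotent,
\[\bar P_ix_{i-1}=P_i\eta_{i-1}-P_iP_{>i}\eta_{i-1}=\bar P_iy_i,\qquad x_{i-1}-\bar P_ix_{i-1}=\eta_{i-1}-P_i\eta_{i-1}.\]
The claim is now \eqref{eq:PI} for the projection $\bar P_i$ and the vector $x_{i-1}$.

\textbf{Claim 2.} We have $\|x_i\|^p\le\|\bar P_iy_i\|^p+\delta^p/m$.

Write $x_i=\bar Z_i\bar P_iy_i+\bar Z_i(1-\bar P_i)y_i$.
Lemma \ref{lem:absorb} gives $\|x_i\|\le\|\bar P_iy_i\|+\varepsilon\delta$.
Both norms lie in $[0,\delta]$, where the $p$th power is $p\delta^{p-1}$-Lipschitz.
The claim follows from the choice of $\varepsilon$.

Combining the two claims and summing over $i$ gives
\[c\sum_{i=1}^m\|\eta_{i-1}-P_{i,\kappa}\eta_{i-1}\|^p\le\|x_0\|^p+\delta^p\le2\delta^p.\]
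The points $\eta_i$ do not depend on $\kappa$, so we may also sum over $\kappa$.
There is then an index $i$ with
\[\sum_{\kappa=1}^k\|\eta_{i-1}-P_{i,\kappa}\eta_{i-1}\|^p\le\frac{2k}{cm}\,\delta^p.\]
We conclude by taking $\eta:=\eta_{i-1}$ and using item i of Observation \ref{obs:basic}.
\end{proof}

\subsection{Halving the displacement}

\begin{proposition}\label{prop:halving}
There are integers $\ell,r\ge1$ and a constant $M'$, depending only on the action, with the following property.
Let $\bv$ be a horseshoe such that $G(\bv)$ is a subgroup of $G$, let $\xi\in E$, and put $D:=\disp(S(\bv),\xi)$.
Then there are a child $\bv^i$, for the parameters $\ell,r$, and a point $\eta\in E$ such that
\[\|\eta-\xi\|\le M'D\quad\text{and}\quad\disp(S(\bv^i),\eta)\le D/2.\]
\end{proposition}

\begin{proof}
Fix an integer $\ell>p$. The integer $r$ is chosen below.
Put $m:=|I|=2^{\ell r}$ and $k:=120$.
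Let $A_{i,\kappa}$ be the group of order three generated by $s_\kappa(\bv^i)$.
These are subgroups of $G$ by Proposition \ref{prop:boxes}, and they commute for distinct $i$ by Lemma \ref{lem:children}.
For each $\kappa$, the group $\prod_iA_{i,\kappa}$ is the image of the homomorphism
\[\F_3^I\to G,\qquad f\mapsto\prod_{i\in I}s_\kappa(\bv^i)^{f(i)}.\]
By Proposition \ref{prop:boxes}, the indicator function of a box moves $\xi$ by at most $C_\ell2^rr^6D$.
By Proposition \ref{prop:rank-one}, the hypothesis of Proposition \ref{prop:selection} then holds with
\[\delta:=2^\ell(C\log m)^{\ell-1}\,C_\ell\,2^rr^6\,D.\]
We obtain $i$ and $\eta$ with $\|\eta-\xi\|\le M\delta$ and
\[\disp(S(\bv^i),\eta)\le2\Big(\frac{2k}{cm}\Big)^{1/p}\delta\le C'\,r^{\ell+5}\,2^{(1-\ell/p)r}\,D,\]
where $C'$ depends only on $p,c,\ell$.
Since $\ell>p$, we can fix $r$ so that the factor in front of $D$ is at most $1/2$.
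Then $M\delta=M'D$ for a constant $M'$ independent of $\bv$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
An equivalent renorming only changes the constant $K$.
By Lemma \ref{lem:renorm} we may thus assume that $G:=G(\bu)$ acts by isometries and that \eqref{eq:PI} holds.
Put $D:=\disp(S(\bu),\xi)$, $\bv_0:=\bu$ and $\xi_0:=\xi$.
Applying Proposition \ref{prop:halving} repeatedly gives horseshoes $\bv_j$ and points $\xi_j$, with $\bv_{j+1}$ a child of $\bv_j$, such that
\[\disp(S(\bv_j),\xi_j)\le2^{-j}D,\qquad\|\xi_{j+1}-\xi_j\|\le2^{-j}M'D.\]
In particular $\|\xi_j-\xi\|\le2M'D$ for all $j$.
Let $t_j$ be the shift of $\bv_j$ and put $g_j:=x_{123}(t_j)$.
This is a product of two elements of $S(\bv_j)$. Hence $g_j\in G$ and
\[\|g_j\xi-\xi\|\le2\|\xi_j-\xi\|+\|g_j\xi_j-\xi_j\|\le(4M'+2)D.\]
The support of $g_j$ meets the first track in $\dom t_j$.
These sets strictly decrease by Lemma \ref{lem:children}, so the $g_j$ are pairwise distinct.
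\end{proof}

\section{Topological full groups}

We now prove the remaining statements of the introduction.

\subsection{Sofic shifts}\label{sec:sofic}

The first two lemmas are standard. We include their proofs for completeness.

\begin{lemma}\label{lem:dichotomy}
Let $X$ be a sofic shift. Then either:
\begin{itemize}
\item $X$ is countable and has zero entropy; or
\item $X$ has positive entropy, and there are distinct words $\alpha_0,\alpha_1$ of equal length all of whose concatenations occur in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Present $X$ by a right-resolving graph.
Suppose that some vertex has two distinct first-return loops $\gamma,\gamma'$.
The paths $\gamma\gamma'$ and $\gamma'\gamma$ are distinct and have the same source, so their labels $\alpha_0,\alpha_1$ are distinct.
We are then in the second case.
Otherwise, each strongly connected component containing an edge is a single cycle.
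There are then countably many bi-infinite paths, and polynomially many paths of a given length.
\end{proof}

\begin{lemma}\label{lem:countable}
If $X$ is a countable $\Z$-subshift, then $[[X]]$ is amenable.
\end{lemma}

\begin{proof}
Let $H$ be the group of pairs $(g,c)$, where $g\in[[X]]$ and $c\colon X\to\Z$ is continuous with $g(x)=c(x)\cdot x$.
The product is $(g,c)(h,c')=(gh,c\circ h+c')$.
Since $H$ maps onto $[[X]]$, it suffices to show that $H$ is amenable.
Let $X^{(\lambda)}$ be the Cantor--Bendixson derivatives of $X$, indexed by ordinals.
They are closed, invariant and eventually empty.
The pairs with $c=0$ on $X^{(\lambda)}$ form a normal subgroup $H_\lambda$.
We have $H_0=\{1\}$, and $H_\lambda=H$ for large $\lambda$.
By compactness, $H_\lambda=\bigcup_{\mu<\lambda}H_\mu$ when $\lambda$ is a limit ordinal.

If $(g,c)\in H_{\lambda+1}$, then $\{x\in X^{(\lambda)}:c(x)\ne0\}$ is compact and discrete, hence finite.
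Restricting to $X^{(\lambda)}$ therefore embeds each finitely generated subgroup of $H_{\lambda+1}/H_\lambda$ into $\Z^F\rtimes\Sym(F)$ for some finite set $F$.
So $H_{\lambda+1}/H_\lambda$ is amenable, and we conclude by transfinite induction.
\end{proof}

\begin{lemma}\label{lem:embed}
If $X$ is a sofic shift of positive entropy, then $[[X]]$ contains a copy of $G(\bu)$ for some horseshoe $\bu$.
\end{lemma}

\begin{proof}
Take $\alpha_0,\alpha_1$ from Lemma \ref{lem:dichotomy}.
There are $2^j$ concatenations of $j$ of these words, while the number of words of a given length with a period at most $4$ is bounded.
So some concatenation $\omega$, of length at least $5$, has no period at most $4$.
Write $[w]$ for the set of points of $X$ in which the word $w$ starts at position $0$, and put $Y:=[\omega]$.
The sets $Y,\sigma Y,\dots,\sigma^4Y$ are pairwise disjoint.
We identify their union with $Y\times\{1,\dots,5\}$ via $(y,a)\mapsto\sigma^{a-1}y$.

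Let $u_\beta$ be the restriction of $\sigma^{|\omega|+|\alpha_0|}$ to $[\omega\alpha_\beta\omega]$.
Then $u_0,u_1$ are orthogonal partial bijections of $Y$.
The domain of $u_{\beta_q}\cdots u_{\beta_1}$ is the non-empty set $[\omega\alpha_{\beta_1}\omega\cdots\alpha_{\beta_q}\omega]$, so $\bu=(u_0,u_1)$ is a horseshoe.
Each generator $x_{abc}(u_\beta)$ permutes three disjoint clopen sets by powers of $\sigma$.
Extending by the identity thus embeds $G(\bu)$ into $[[X]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Item i implies item ii by Lemmas \ref{lem:dichotomy} and \ref{lem:countable}.
Countable amenable groups have the Haagerup property \cite{CCJJV01}, so ii implies iii.
Hilbert spaces are superreflexive, so iii implies iv.
Finally, if the entropy is positive, then iv fails by Lemma \ref{lem:embed} and Theorem \ref{thm:A}.
\end{proof}

\subsection{Absence of relative property (T)}\label{sec:relT}

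We use the recurrence of $\Z^d$, $d\le2$, in the following form, see \cite[Chapter 2]{LP16}: there are finitely supported functions on $\Z^d$ that equal $1$ at the origin and have arbitrarily small Dirichlet energy.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Omega\subset[[X]]$ be infinite and enumerate $[[X]]=\{h_1,h_2,\dots\}$.
By recurrence, for each $q\ge1$ there is a finitely supported $f_q\colon\Z^d\to\R$ with
\begin{equation}\label{eq:energy}
f_q(0)=q,\qquad\sum_{|v|\le q}\ \sum_{j\in\Z^d}|f_q(j+v)-f_q(j)|^2\le2^{-q}.
\end{equation}

\textbf{Claim.} For each $q$ there are $g_q\in\Omega$ and $x_q,x_q'\in X$ such that:
\begin{enumerate}[(a)]
\item $c_h(j\cdot x_q)=c_h(j\cdot x_q')$ for all $h\in\{h_1,\dots,h_q\}$ and $j\in\supp f_q$;
\item $(c_{g_q}(x_q),c_{g_q}(x_q'))$ is not of the form $(j,j)$ with $j\in\supp f_q$.
\end{enumerate}

If $c_g(x)\notin\supp f_q$ for some $g\in\Omega$ and $x\in X$, take $g_q=g$ and $x_q=x_q'=x$.
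Otherwise, the infinitely many distinct functions $c_g$, $g\in\Omega$, all take values in the finite set $\supp f_q$.
The functions $x\mapsto c_h(j\cdot x)$ appearing in (a) generate a finite partition of $X$, and only finitely many of the $c_g$ can be constant on all of its atoms.
Take $g_q\in\Omega$ and two points $x_q,x_q'$ of one atom at which $c_{g_q}$ has different values.
This proves the claim.

For $x\in X$ the formula $h_x(j):=j+c_h(j\cdot x)$ defines an action of $[[X]]$ on $\Z^d$.
Let $\pi_q$ be the permutation representation on $\ell^2(\Z^d\times\Z^d)$ given by the product of the actions at $x_q$ and $x_q'$.
Put
\[\zeta_q:=\sum_jf_q(j)\,\delta_{(j,j)}.\]
Fix $h\in[[X]]$ and let $q$ be so large that $h\in\{h_1,\dots,h_q\}$ and $|c_h|\le q$.
By (a) and \eqref{eq:energy},
\[\|\pi_q(h)\zeta_q-\zeta_q\|^2=\sum_j|f_q(j)-f_q(h_{x_q}(j))|^2\le2^{-q}.\]
Hence $b(h):=(\pi_q(h)\zeta_q-\zeta_q)_{q\ge1}$ is square summable.
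It is a cocycle for $\pi:=\bigoplus_q\pi_q$, so that $h\xi:=\pi(h)\xi+b(h)$ is an isometric action on a Hilbert space.
At the point $(c_{g_q}(x_q),c_{g_q}(x_q'))$ the vector $\pi_q(g_q)\zeta_q$ takes the value $f_q(0)=q$, whereas $\zeta_q$ vanishes by (b).
Thus $\|b(g_q)\|\ge q$, and $\Omega$ is unbounded for this action.
\end{proof}

\subsection{A minimal planar subshift}\label{sec:simple}

\begin{proof}[Proof of Corollary \ref{cor:D}]
List the periodic sequences of $\{0,1\}^\Z$ as $\omega_0,\omega_1,\dots$.
For $b\in\Z$ let $\nu(b)$ be the $2$-adic valuation of $3b+1$.
Each fibre $\nu^{-1}(j)$ is a residue class modulo $2^{j+1}$.
Define a configuration on $\Z^2$, over the alphabet $\{0,1\}\times\Z/5\Z$, by
\[z(a,b):=\big(\omega_{\nu(b)}(a),\ b\bmod5\big),\]
and let $X$ be its orbit closure.
Every finite pattern of $z$ repeats along a finite index subgroup of $\Z^2$, so $X$ is minimal.

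The configuration $z$ has no period $(a,b)\ne(0,0)$.
Indeed, if $b=0$ then all the $\omega_j$ would have period $a$, and if $b\ne0$ then they would all be translates of finitely many sequences.
The fixed point set of an element of $\Z^2$ is closed and invariant, so it is empty or equal to $X$.
Hence the action on $X$ is free.

Let $Y\subset X$ consist of the configurations whose second coordinate at the origin is $0$.
Its five vertical translates partition $X$, and we use them as tracks.
Let $u_\beta$ be the horizontal shift restricted to the points of $Y$ whose first coordinate at the origin is $\beta$.
By the Chinese remainder theorem, each $\omega_j$ appears in $z$ in a row whose index is divisible by $5$.
Thus every binary word is read in such a row, and $\bu=(u_0,u_1)$ is a horseshoe on $Y$.
Each generator of $G(\bu)$ has order three and cyclically permutes three disjoint clopen sets by shifts, so
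\[G(\bu)\subset\mathsf A(X)\subset[[X]].\]
By Theorem \ref{thm:A}, none of these groups acts properly on a superreflexive space.
This proves item i.

The group $\mathsf A(X)$ is finitely generated and simple by Theorem \ref{thm:Nek}.
Restricting the actions of Theorem \ref{thm:C} shows that none of its infinite subsets has relative property (T).
For a residually finite example, take the subgroup $G(\bu)$ that Lemma \ref{lem:embed} provides in the full group of $\{0,1\}^\Z$.
The full shift is topologically free, so Theorems \ref{thm:A} and \ref{thm:C} apply in the same way.
This group preserves each periodic orbit and the periodic points are dense, hence it is residually finite.
\end{proof}

\begin{remark}
In these examples the infinite set produced by Theorem \ref{thm:A} must depend on the action, by Theorem \ref{thm:C}.
In the proof, this dependence includes the choice of one child among $2^{\ell r}$ at every generation.
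Our argument uses the group action throughout, and we do not know whether the full group of the full shift embeds coarsely into a Hilbert space.
\end{remark}

\end{document}
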